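\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{la}[thm]{Lemma}
\newtheorem{dftemp}[thm]{Definition}
\newtheorem{rmktemp}[thm]{Remark}
\newenvironment{df}{\begin{dftemp}\normalfont}{\end{dftemp}}
\newenvironment{rmk}{\begin{rmktemp}\normalfont}{\end{rmktemp}}
\newenvironment{ls}{\begin{itemize}}{\end{itemize}}
\newenvironment{pf}{\smallskip\noindent\emph{Proof}\quad}%
{\hfill$\square$\par\smallskip}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpt}{\mbox{\~CPT}}
\newcommand{\cptc}{\cpt+Card}
\newcommand{\cpto}{\cpt+Coset}
\newcommand{\op}[1]{\ensuremath{\mathrm{#1}}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Alt}{\op{Alt}}
\newcommand{\supp}{\op{supp}}

\title{Choiceless Computation With Cosets\\
Captures Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

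\begin{document}
\maketitle

\begin{abstract}
Can every efficiently decidable property of unordered structures be
decided efficiently without arbitrary choices?  We add one data type,
cosets of bijections, to the choiceless language of Blass, Gurevich,
and Shelah.  Its operations are isomorphism-invariant and computable in
polynomial time.  We prove that the resulting language, which has no
choice construct of any kind, builds an ordered copy of every finite
structure in quasi-polynomial time.  It therefore captures
quasi-polynomial time on all finite structures.  The main step is a
choiceless treatment of large alternating groups of automorphisms, where
Babai's algorithm picks one of factorially many orderings.  Under
polynomial bounds, the language is a logic contained in polynomial time.
It solves unordered systems of linear equations, and it captures
polynomial time on every class that excludes a topological minor, in
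particular on structures of bounded degree.  Whether it captures
polynomial time on all structures remains open.
\end{abstract}

\section{Introduction}

A Turing machine receives a finite structure as a string, and writing
the string imposes an order on the elements.  The machine may consult
this order freely, provided its answer does not depend on it.  Since the
proviso is undecidable, one would like a language that expresses exactly
the polynomial time queries and guarantees invariance by its syntax.
Gurevich \cite{logic} made the request precise and conjectured that it
cannot be met.

Blass, Gurevich, and Shelah \cite{bgs} approached the problem by
forbidding arbitrary choices while allowing parallelism and arbitrary
finite sets.  In \cite{bgs2} they studied the resulting class \cptc,
choiceless polynomial time with counting, and asked whether it is all of
PTime.  Their proposed counterexamples involving Cai-F\"urer-Immerman
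graphs, multipedes, and matchings all turned out to lie in the class
\cite{drr,aggp,adh}.  A recent preprint \cite{openai} answers the
question negatively, by means of linear equations over the three-element
field.  Fixpoint logic with rank operators also falls short
\cite{lichter}.

There remains the question of how much the absence of choice must cost.
A choiceless program can try all $n!$ orderings of its input.  On
special classes it can do far better; Grohe \cite{grohe} showed that
fixpoint logic with counting captures PTime whenever a minor is
excluded.  But we know of no earlier choiceless model that captures a
deterministic time class between polynomial and exponential time on all
structures.

We show that the cost is at most quasi-polynomial, that is,
$2^{(\log n)^{O(1)}}$, once a state may contain one more kind of object.
A program that cannot choose an ordering can still keep the set of all
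orderings that it has not yet ruled out.  If this set is a coset of a
permutation group, then it can be stored in polynomial space, although
none of its members may be definable.  We add such cosets to the
language BGS of \cite{bgs}, with a few elementary operations, and call
the result BGS+Coset.  Our main result, Theorem~\ref{main}, is that
\emph{a query on finite structures is decidable in quasi-polynomial time
if and only if a BGS+Coset program decides it in quasi-polynomial time.}

The polynomially bounded programs form a logic \cpto\ contained in
PTime.  We have not been able to decide whether it captures PTime.  We
do show, in Theorem~\ref{top}, that it captures PTime on every class
with an excluded topological minor.  These classes include those of
Grohe's theorem, and they also include the graphs of degree three, on
which fixpoint logic with counting fails \cite{cfi}.

Our debt to the literature on graph isomorphism is large.  Cosets of
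orderings were introduced for canonization by Babai and Luks \cite{bl},
and Schweitzer and Wiebking \cite{sw} treated them as constituents of
hereditarily finite objects.  Babai gave quasi-polynomial algorithms for
isomorphism \cite{babai,helfgott} and canonical forms \cite{canon}; the
bound $n^{O(\log n)}$ for isomorphism has recently been announced
\cite{hj}.  Grohe and Marx \cite{gm} treated excluded topological
minors.  All these algorithms read ordered inputs.  Any canonization
algorithm yields a logic in the broad sense of \cite{logic}, if one
writes the whole algorithm into the semantics, but that does not tell us
whether its choices were needed.  Our basic operations know nothing
about the relations of the input, and canonization is a program written
in the language.

On the logical side, cosets of abelian groups were simulated inside
\cptc\ in \cite{aggp}.  Dahan \cite{dahan,dahan2} has studied an
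operator giving the order of a permutation group with definable
generators; our cosets need not have definable generators or members.
Another approach \cite{gh,ls} permits choices that are certified to be
symmetric.  We use no choices, symmetric or otherwise.

Section~\ref{data} defines the language.  Section~\ref{place} shows that
Luks's recursion can be expressed in it and deduces the result on
topological minors.  Section~\ref{cert} does the same for Babai's local
certificates.  They lead to two cases, according to whether a certain
large alternating group is induced by actual automorphisms.  If it is
not, Section~\ref{asym} reduces the group; here a short recursion
replaces Babai's Split-or-Johnson routine.  If it is, an ordinary
algorithm orders the set on which that group acts, in any way at all.
This is the step that a choiceless program cannot imitate, and
Section~\ref{sym}, the principal new part of the proof, replaces it.
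Section~\ref{time} adds up the costs.

\section{Background}\label{background}

We refer to \cite{bgs,bgs2} for the definition of BGS, and we always
include the cardinality function.  States are built on the hereditarily
finite sets over the atoms of the input.  A rule can be executed for all
members of a set in parallel, but no rule selects a member.  A time
bound limits both the number of stages and the number of active objects.
A program that exceeds its bound rejects.

We describe programs informally, using three familiar facts.  First, on
\emph{numerical} data, meaning sets that involve no atoms, BGS simulates
Turing machines with polynomial overhead.  Second, it simulates
recursive procedures, including parallel calls, with polynomial
overhead: the local variables become dynamic functions of the stack of
calls.  Third, for a structure with $m$ elements and relations of arity
at most $k$, it computes the stable coloring of tuples of length at most
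$k$ in time $m^{O(k)}$; see \cite{otto}.  The color of a tuple is a
number, which we call its \emph{type}.  It determines the atomic facts
about the tuple and the types of its rearranged subtuples.  For a tuple
shorter than $k$, it also determines how many one-point extensions have
each type.

Logarithms have base 2, a number $n$ is the set $\{0,\dots,n-1\}$, and
maps act on the right.  A \emph{section} of a group is a quotient of a
subgroup.  An action on a set $T$ is \emph{giant} if its image contains
$\Alt(T)$.  We write $G_T$ for a setwise stabilizer.

For a numerical permutation group given by generators, the following can
be computed in polynomial time \cite{seress,kl,bls}: membership, order,
orbits, block systems, pointwise stabilizers, kernels and inverse images
under actions, a chief series through a given normal subgroup, the
natural actions of alternating composition factors, and the product
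structure in the next theorem.

\begin{thm}[\cite{cameron,maroti}]\label{prim}
A primitive group $Q$ of degree $b$ has order at most $b^{1+\log b}$, or
is one of four Mathieu groups, or satisfies
$\Alt(m)^k\leq Q\leq\Sym(m)\wr\Sym(k)$ and acts on the $k$-tuples of
$s$-element subsets of $m$, where $1\leq s\leq m/2$.
\end{thm}

Given a permutation group $G$ and a giant action $\psi$ of $G$ on $T$,
call a point \emph{affected} if $\psi$ is not giant on its stabilizer.

\begin{thm}[\cite{babai}]\label{unaff}
Suppose that the orbits of $G$ have size at most $n$ and that
$|T|>\max\{8,2+\log n\}$.  Then $\psi$ is giant on the pointwise
stabilizer of the set of all unaffected points.  On an affected orbit
$\Delta$, the orbits of $\ker\psi$ have size at most $|\Delta|/|T|$.
\end{thm}

The following is a special case of \cite[Thm.~5.2A]{dm}.

\begin{thm}\label{jordan}
Let $\ell$ be sufficiently large and $m\geq\ell^3$.  Every subgroup of
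index at most $2^{\ell+2}$ in $\Sym(m)$ preserves a unique set $\sigma$
with $|\sigma|\leq\ell$ such that it contains $\Alt(m-\sigma)$.
\end{thm}

We also use the fact that a 6-transitive action is giant \cite{cameron}.
Finally, $\Gamma_d$ is the class of groups whose composition factors
embed in $\Sym(d)$.  It is closed under sections and extensions
\cite{luks}, and its primitive members of degree $b$ have order at most
$b^{c}$, where $c$ depends only on $d$ \cite{bcp}.

\section{Cosets as Data}\label{data}

\subsection{The Language}

\begin{df}
A \emph{coset} is a nonempty set $\Lambda$ of bijections from one finite
set $X$ onto another, such that $\lambda\mu^{-1}\nu\in\Lambda$ whenever
$\lambda,\mu,\nu\in\Lambda$.  An \emph{ordering} of $X$ is a bijection
onto the number $|X|$.  A coset of orderings has the form $\lambda G$
for a unique $G\leq\Sym(|X|)$, called its \emph{group}.
\end{df}

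The objects of BGS+Coset are generated from the atoms by forming finite
sets of objects and cosets between finite sets of objects.  Cosets are
objects of a third kind.  They have no members in the sense of the
language's $\in$, so a program cannot iterate over one.  An active coset
counts as one object, and it makes its domain and range active.

We add the following basic functions.  Except in \op{Dom} and \op{Hull},
the cosets involved are cosets of orderings.  Here $\Lambda$ has domain
$X$ and group $G$, and groups are specified by generators.  Unsuitable
arguments produce the value 0.  Three functions inspect a coset.
\begin{ls}
\item $\op{Dom}(\Lambda)=X$.
\item $\op{Pos}(\Lambda,a)=\{a^\lambda:\lambda\in\Lambda\}$, the set of
possible positions of $a$.
\item $\op{Grp}(\Lambda)$ is a standard generating set for $G$.  For
each $i<j$ it contains the lexicographically first element of $G$, if
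any, that fixes $0,\dots,i-1$ and sends $i$ to $j$.
\end{ls}
Six functions construct cosets.
\begin{ls}
\item $\op{All}(X)$ consists of all orderings of $X$.
\item $\op{Shift}(\Lambda,\pi)=\Lambda\pi$, for $\pi\in\Sym(|X|)$.
\item $\op{Hull}(S)$ is the smallest coset that includes all the cosets
and contains all the bijections in $S$.  These must have a common domain
and range.
\item $\op{Sum}(\Lambda,f)$ is a lexicographic sum.  Here $f$ assigns to
the elements $a\in X$ cosets with disjoint domains, and the size of the
domain and the group of $f(a)$ must depend only on
$\op{Pos}(\Lambda,a)$.  An ordering in the sum arranges these domains
according to a member of $\Lambda$ and orders each of them according to
a member of its own coset.
\item $\op{Ind}(\Lambda,\rho)$ extends $\Lambda$ along an action
$\rho:G\to\Sym(k)$.  Let $X_\rho$ be the set of pairs
$(i,\lambda G_i)$, where $i$ is the least point of an orbit of $\rho$,
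$G_i$ is its stabilizer, and $\lambda\in\Lambda$.  Each $\lambda$ orders
$X_\rho$ by
$$
\lambda^\rho:(i,\lambda g^{-1}G_i)\mapsto i^{\rho(g)},
$$
and $(\lambda g)^\rho=\lambda^\rho\rho(g)$.  The value is the coset of
orderings ``$\lambda$ followed by $\lambda^\rho$'' of the disjoint union
of $X$ and $X_\rho$.
\item $\op{Meet}(\Lambda,\Lambda',Z)=\Lambda\cap\Lambda'$, provided that
$Z$ is a subgroup of the group of $\Lambda'$, that $G$ normalizes $Z$,
and that $\Lambda'\subseteq\Lambda Z$.
\end{ls}
The proviso makes the last intersection a nonempty inverse image under
the quotient map $\Lambda\to\Lambda Z/Z$.  Unrestricted intersection of
cosets, which is at least as hard as graph isomorphism, is not provided.

\begin{prop}\label{sim}
Bounded BGS+Coset programs define isomorphism-invariant queries.  A
program with time bound $T(n)\geq n$ can be effectively converted into a
Turing machine with time bound $T(n)^{O(1)}$.
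\end{prop}

\begin{pf}
The new functions commute with renaming the atoms, so runs on isomorphic
inputs are isomorphic.

The machine keeps a table with one entry for each object.  The entry for
a coset lists its domain, its range, one member $\lambda$, and
generators of $\lambda^{-1}\Lambda$.  Equality of cosets and all the
provisos reduce to membership and order computations.  The hull of
cosets $\lambda_iG_i$ is
$\lambda_0\langle G_i,\lambda_0^{-1}\lambda_i\rangle_i$.  The group of a
sum is generated by the groups of the summands and a copy of $G$.  For
\op{Grp} and \op{Ind} we need only stabilizers and coset
representatives.  For \op{Meet}, write $\Lambda=\lambda G$.  The pairs
$(g,gz)$ with $g\in G$ and $z\in Z$ form a permutation group.  Take the
inverse image of $\lambda^{-1}\Lambda'$ under its second projection.
The first projection of the result is $G\cap\lambda^{-1}\Lambda'$.

Thus each basic function takes polynomial time.  Terms have fixed depth,
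so one stage takes time polynomial in the size of the state, as it does
for BGS.
\end{pf}

In particular, the polynomially bounded programs form a logic in the
sense of \cite{logic}, contained in PTime.  We call it \cpto.

\begin{rmk}
Consider a linear system over $\mathbb Z/q$ whose rows are indexed by an
unordered set $I$.  Each column, and also the right side, acts by
translation on $I\times\mathbb Z/q$.  The system is solvable just when
the hull of the columns and the identity is unchanged by adding the
right side.  So solvability of such systems is in \cpto.
\end{rmk}

\subsection{Derived Operations}

From now on all cosets are cosets of orderings.  The group
$\Lambda^*=\lambda G\lambda^{-1}$ of permutations of $X$ does not depend
on $\lambda\in\Lambda$.  Its orbits, which we call the \emph{orbits of
$\Lambda$}, are found and linearly ordered by means of \op{Pos}.  It
also acts on each $X_\rho$.

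We can \emph{restrict} $\Lambda$ to a union of orbits, or \emph{rename}
its points, by taking a sum whose summands have at most one point.  We
can \emph{concatenate} cosets by summing over a single ordering.
\op{Hull} tests inclusion, and together with \op{Shift} it produces
$\Lambda Z$ for a group $Z$ normalized by $G$.  Given $H\leq G$, we can
\emph{split} $\Lambda$ into the cosets $\lambda H$, at a cost polynomial
in $|X|$ and the index, by applying \op{Ind} to the action on the cosets
of $H$.

We call $X_\rho$ the \emph{unordered copy} of the set on which $\rho$
acts.  Often we write $\hat Y$ for the numerical set, $Y$ for its copy,
and simply $\lambda$ for the bijection $\lambda^\rho$ between them.  The
\emph{induced} coset $\Lambda^Y$ of these bijections is a restriction of
$\op{Ind}(\Lambda,\rho)$.  If $\hat Y$ consists of tuples or sets of
positions, then all members of $\lambda G_i$ send the same tuple or set
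to $i$, and \op{Pos} reveals it.  So we may rename $Y$ as a set of
actual tuples or sets.  Similarly, the copy made from a subcoset of
$\Lambda$ is identified with the copy made from $\Lambda$ by shifts and
inclusion tests.

Finally, we can \emph{pull back} a subcoset $C\subseteq\Lambda^Y$ to
$\{\lambda\in\Lambda:\lambda^\rho\in C\}$.  Apply \op{Meet} to
$\op{Ind}(\Lambda,\rho)$ and the concatenation of $\op{All}(X)$ with
$C$, taking $Z=\Sym(|X|)$, and restrict to $X$.

\section{Placing Strings}\label{place}

\subsection{Statement of the Problem}

A \emph{string} on $X$ is a function $x$ with numerical values, its
letters.  An ordering $\lambda$ turns it into a numerical string
$x^\lambda$.  A coset \emph{decides} $x$ if all its members give the
same $x^\lambda$, or equivalently if $x$ is constant on its orbits.  A
program can then read off this common string.

A construction is \emph{canonical} if it commutes with all bijections
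$X\to X'$.  Every construction below is canonical, because it treats the
members of $X$ as opaque.  Whenever we speak of choosing a block system,
a series, or the like, the choice concerns numerical data and is made by
a fixed deterministic algorithm.

\begin{df}
To \emph{place} $x$ in $\Lambda$ is to construct canonically a subcoset
of $\Lambda$ that decides $x$.  An \emph{automorphism} of $(\Lambda,x)$
is an element of $\Lambda^*$ that preserves $x$.
\end{df}

The following observation will be used constantly.  If $\Lambda'$ is a
subcoset constructed canonically from $(\Lambda,x)$, then every
automorphism maps $\Lambda'$ to itself and so belongs to $\Lambda'^*$.
In particular, a placement contains all the $\lambda\in\Lambda$ that
give its numerical string.

\subsection{Known Algorithms}

Two devices of Luks \cite{luks}, in the form given by Babai and Luks
\cite{bl}, are available at once.

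The first is to work \emph{orbit by orbit}.  As long as $x$ is not
constant on some orbit of the current coset, restrict to the first such
orbit, place $x$ there, and pull the result back.  The orbits treated
are disjoint.  So we need only a procedure for transitive cosets.

The second is to \emph{branch} over a canonical nonempty set of
subcosets of $\Lambda$.  Place $x$ in all of them in parallel, keep the
results that give the lexicographically first string, and take their
hull.  The hull decides $x$, since the members of $\Lambda$ that give a
specified string form a coset.

\begin{prop}\label{luks}
For each $d$, a program places strings in polynomial time in all cosets
whose groups belong to $\Gamma_d$.
\end{prop}

\begin{pf}
For a transitive coset on $n\geq2$ points, choose a system of $b\geq2$
blocks on which the group acts primitively.  Split with respect to the
kernel of this action, and branch.  There are at most $b^c$ branches,
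each with orbits of size at most $n/b$.  By induction, the recursion has
at most $n^{c+1}$ leaves.
\end{pf}

\subsection{Excluded Topological Minors}

We use a result of Grohe, Neuen, and Wiebking, who applied it to
isomorphism testing in much the same way.

\begin{la}[\cite{gnw}]\label{smallclass}
Suppose a graph contains no subdivision of $K_h$ and consists of $h$
vertices $u_1,\dots,u_h$ and a connected set $W$ in which every $u_i$
has a neighbor.  Give each $u_i$ a color of its own.  Then some class of
the resulting stable coloring lies in $W$ and has at most $3h^3$
elements.
\end{la}

\begin{thm}\label{top}
For each $h\geq2$, \cpto\ captures PTime on the structures whose Gaifman
graphs contain no subdivision of $K_h$.
\end{thm}

\begin{pf}
It suffices to build a numerical copy of the input, on which any Turing
machine can then be simulated.  We may assume the vocabulary is
relational.  A \emph{piece} is a pair $(\vec s,W)$, where $\vec s$ lists
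fewer than $h$ distinct elements and $W$ is a component of the Gaifman
graph with these elements removed.  There are polynomially many pieces.
By induction on $|W|$, we tabulate a numerical copy of the substructure
on $\vec s\cup W$, with $\vec s$ distinguished.

Do the following for all $v\in W$ in parallel.  We maintain a set $P$
and a coset on it with group in $\Gamma_d$, where $d=3h^5$.  Initially
$P$ consists of $\vec s$ and $v$, in that order.

Let $\vec u$ list $h$ distinct members of $P$.  Fewer than $\binom h2$
components of $W-P$ are adjacent to all of them, since otherwise we
could join each pair through its own component.  In each such component
take the first class supplied by Lemma~\ref{smallclass}, and let
$F(\vec u)$ be the union of these classes.  Thus $|F(\vec u)|\leq d$.
We enlarge $P$ by all the sets $F(\vec u)$.

To extend the coset, place the string $\vec u\mapsto|F(\vec u)|$ in the
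coset induced on tuples, and pull back.  Now \op{Sum}, with summands
$\op{All}(\{\vec u\}\times F(\vec u))$, gives a coset on the disjoint
union of $P$ and the sets $F(\vec u)$.  Some points of this union
represent the same vertex.  Place this equivalence relation as a string
on pairs, and pass to the coset induced on its classes.  All the groups
involved are in $\Gamma_d$, so Proposition~\ref{luks} applies.

When $P$ stops growing, each component $W'$ of $W-P$ has fewer than $h$
neighbors.  For any list $\vec u$ of them, $(\vec u,W')$ is a piece
already treated.  Form a string on the tuples from $P$ of length at most
$r$, where $r$ bounds $h$ and the arities.  The letter at $\vec u$
records the atomic facts about $\vec s\vec u$ and the multiset of
tabulated copies of the pieces $(\vec u,W')$ just mentioned.  Place this
string.  We obtain a numerical copy of $P$, to which we attach the
copies recorded at its increasing tuples.  This is a copy of the
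substructure on $\vec s\cup W$, because each related tuple lies in $P$
or in one $W'$ and its neighbors.  Keep the lexicographically first
result over all $v$.

Finally, sort and concatenate the copies of the pieces with empty
$\vec s$.
\end{pf}

\section{Local Certificates}\label{cert}

We now begin the procedure for arbitrary groups.  It carries a parameter
$N$, which bounds the size of the domain and exceeds a sufficiently
large constant.  Put
$$
\ell=\lceil\log N\rceil\qquad\text{and}\qquad t=\ell+9.
$$
Let $\Lambda$ be transitive on a set $X$ of $n\geq2$ points.  A
recursive call is \emph{short} if all the orbits it has to treat have
size at most $n/2$.

Choose a system of $b\geq2$ blocks on which the group acts as a
primitive group $Q$.  If $|Q|\leq2^{\ell^6}$, branch as in
Proposition~\ref{luks}; the calls are short.  Otherwise the last
alternative of Theorem~\ref{prim} holds.  In it $k\leq\ell$, and
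$m>\ell^4$ because $|Q|\leq b^mk!$.  Branch over the cosets of the
subgroup that fixes the first of the $k$ coordinates.

Within each branch we have the following situation, and we shall not use
transitivity again.  The group $G$ of the current coset $\Lambda$ has a
giant action $\phi$ of degree $m>\ell^4$, with unordered copy $\Omega$.
Each point of $X$ has a \emph{label}, a nonempty subset of $\Omega$ of a
fixed size at most $m/2$.  The labeling is equivariant under
$\Lambda^*$, and all sets of that size occur equally often.  Let $A$ be
the automorphism group of $(\Lambda,x)$.

For each $t$-element set $T\subseteq\Omega$ we construct Babai's
\emph{local certificate} \cite{babai}.  Begin with the subcoset that
sends $T$ onto $\{0,\dots,t-1\}$, obtained by splitting.  At every step
let $H$ be the current group and $\psi$ its action on these $t$ numbers.
While $\psi$ is giant and $x$ is not constant on some affected orbit,
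take the first such orbit and place $x$ on it, by branching over the
cosets of $\ker\psi$.  These calls are short by Theorem~\ref{unaff}.
Each step increases the number of orbits, so there are at most $n$
steps.  Call the final coset $\Lambda_T$.

Suppose $\psi$ is still giant at the end.  Then $x$ is constant on the
affected orbits.  The elements of $\Lambda_T^*$ that fix all unaffected
points therefore belong to $A$, and by Theorem~\ref{unaff} they form a
group that is giant on $T$.

Define a $t$-ary relation $R$ on $\Omega$ by including, for each $T$,
the enumerations of $T$ in the orders given by members of $\Lambda_T$.
It is computed by splitting with respect to $\ker\psi$.  Being
canonical, it is preserved by $A$.  Call two points \emph{twins} if
interchanging them preserves $R$; this is an equivalence relation.

\begin{la}\label{full}
If a twin class $D$ has more than $0.9m$ elements, then $A$ preserves
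$D$ and is giant on it.
\end{la}

\begin{pf}
$A$ preserves $D$ because no other class is as large.  For
$T\subseteq D$, one enumeration of $T$ is in $R$, and hence all are.  So
$\psi$ is giant at the end, and $A_T$ is giant on $T$.  It follows that
two 6-tuples of distinct points of $D$ that differ in one entry lie in
the same orbit of $A$.  Thus $A$ is 6-transitive on $D$.
\end{pf}

\section{The Asymmetric Case}\label{asym}

Suppose that no twin class has more than $0.9m$ elements.  The first
half of the next proof is a form of Babai's Design Lemma \cite{babai}.
The peeling in the second half is borrowed from the theory of teaching
sets \cite{teach}.

\begin{la}\label{reduce}
A program canonically constructs a nonempty set of at most $m^{O(t)}$
cosets on $\Omega$, such that no prime greater than $0.9m$ divides the
order of any of their groups.  It takes time $m^{O(t+\log m)}$, apart
from $m^{O(t)}$ auxiliary placements.  Each of these has a domain of
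size $m^{O(\log m)}$ and a group isomorphic to $\Sym(v)$ for some
$v\leq m/10$.
\end{la}

\begin{pf}
Compute the types in $(\Omega,R)$ of tuples of length at most $t+2$.
Each tuple $S$ of length at most $t$ partitions the points $u$ into
ordered classes according to the type of $Su$.  If for some $S$ all
classes have size at most $0.9m$, then for every such $S$ output the
concatenation of the cosets \op{All} on the classes.

Otherwise each $S$ has a class $C_S$ of size greater than $0.9m$, and
$C_{Su}\subseteq C_S-\{u\}$.  For $S$ shorter than $t$, join distinct
$u,w\in C_S$ by an edge if $w\notin C_{Su}$.  The non-adjacent pairs of
distinct points all have the same type over $S$.  This type contains
more than half of all pairs, so it equals its converse.  We thus have an
undirected regular graph of degree less than $m/10$.

We claim that one of these graphs has an edge.  Suppose not.  Then
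$C_{Su}=C_S-\{u\}$ for $u\in C_S$.  Let $B$ be another class over $S$,
and consider the sets $C_{Sw}$ for $w\in B$.  Each point of $C_S$ lies
in the same number $a$ of them, and each pair of distinct points lies in
the same number $a'$.  If one of the sets were smaller than $C_S$, then
$a>a'$.  The Gram matrix of the incidence vectors of the points, having
$a$ on the diagonal and $a'$ elsewhere, would be non-singular.  That
gives $|B|\geq|C_S|$, which is false.  By induction, then,
$C_S=C_\varnothing-S$ for all $S$.  So we can replace an entry of a
tuple in $R$ that lies in $C_\varnothing$ by any unused point of
$C_\varnothing$ without leaving $R$.  A transposition is achieved by at
most three such replacements.  Hence $C_\varnothing$ consists of twins,
contrary to hypothesis.

Treat in parallel all $S$ whose graph has an edge.  If the graph is a
disjoint union of cliques, these have a common size, at least 2 and at
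most $m/10+1$.  Output the sum, over all orderings of the set of
cliques, of the cosets \op{All} on the cliques, concatenated with
$\op{All}(\Omega-C_S)$.

Otherwise some non-adjacent pair of distinct points has a common
neighbor, and therefore every such pair has one.  For each $u\in C_S$
let $V$ be the set of its neighbors.  The \emph{trace} of $w\in C_{Su}$
is its set of neighbors in $V$.  Traces are nonempty, so each is shared
by fewer than $m/10$ points.  Let $\mathcal E_0$ be the family of
traces, and put $r=\lceil\log m\rceil$.

Every nonempty subfamily of $\mathcal E_0$ has a member that is singled
out by $r$ conditions of the form ``contains $v$'' or ``omits $v$.''
Indeed, as long as two members remain, some condition holds for at least
one and at most half of the remaining members.  Obtain
$\mathcal E_{j+1}$ from $\mathcal E_j$ by removing all members that can
be so singled out.  A triple
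$(j,\vec v,\vec\eps)\in m\times V^r\times2^r$ \emph{names} a trace if
that trace is the only member of $\mathcal E_j$ satisfying the
conditions described by $\vec v$ and $\vec\eps$.  Every trace has a
name.

Define a string on $V^{r+1}$ as follows.  The letter at $(\vec v,w)$
lists the pairs $(j,\vec\eps)$ for which $(j,\vec v,\vec\eps)$ names a
trace containing $w$, each with the number of points having that trace.
Place it in the coset induced by $\op{All}(V)$; this is the auxiliary
placement.  The resulting orderings of $V$ all turn $\mathcal E_0$, with
its multiplicities, into the same numerical family, which we can read
from the string.  So they induce a coset on $\mathcal E_0$.  Over it,
sum the cosets \op{All} on the sets of points with a given trace, and
concatenate with $\op{All}(\Omega-C_{Su})$.  The group of this output is
built from sections of symmetric groups of degree at most $m/10$.
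\end{pf}

The auxiliary placements are made by our own procedure, with a new
parameter $N$ suited to their domains.

The cosets of the lemma lie in $\Lambda^\Omega$ if $\phi(G)=\Sym(m)$.
If $\phi(G)=\Alt(m)$, add their shifts by the transposition $(0\;1)$,
split each with respect to the even part of its group, and keep the
pieces that lie in $\Lambda^\Omega$.  In either case pull them back to
$\Lambda$ and branch.  We refer to these recursive calls as
\emph{reductions}.

\section{The Symmetric Case}\label{sym}

Now suppose that there is a twin class $D$ with more than $0.9m$
elements.  Replace $\Lambda$ by the subcoset that sends $D$ to an
initial segment.  This is the pullback of the concatenation of
$\op{All}(D)$ and $\op{All}(\Omega-D)$, or of one of its two halves.
From now on $\phi$ denotes the action on $\hat D$, and
$m=|D|\geq0.9\ell^4$.  By Lemma~\ref{full}, $A$ is giant on $D$.  As we
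pass to smaller canonical subcosets, $A$ remains inside $\Lambda^*$, and
so $\phi$ remains giant.

We shall place $x$ using only short calls, without ever ordering $D$.

\subsection{Supports}

In this section a \emph{point} is an element of the unordered copy of
any action of $G$ whose orbits have size at most $2N$.  This includes
the elements of $X$ and of $D$.  Theorem~\ref{jordan} applies to the
group induced on $D$ by the stabilizer of a point $y$, whether we take
the stabilizer in $\Lambda^*$ or in $A$.  It yields two \emph{supports}
$$
\supp(y)\subseteq\supp_A(y)\subseteq D,
$$
each of size at most $\ell$.  Call $y$ \emph{good} if they are equal.
Each element of $D$ is good, and its support consists of itself.

For $T\subseteq D$ with $|T|\geq t$, a point is affected by the action
of $A_T$ on $T$ exactly when $\supp_A(y)$ meets $T$.  The corresponding
statement holds for $\Lambda^*$.  So Theorem~\ref{unaff} gives the
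following.

\begin{la}\label{local}
Let $|T|\geq t$, and fix finitely many actions.  The elements of $A_T$
that fix all their points $y$ with $\supp_A(y)\cap T=\varnothing$ form a
group that is giant on $T$.  The same holds with $\Lambda^*$ and \supp\
in place of $A$ and $\supp_A$.
\end{la}

The supports $\supp(y)$ come from an equivariant numerical function, so
a program can compute them.  It can also compute the others, although it
does not know $A$.

\begin{la}
The supports $\supp_A(y)$ can be computed with short calls.
\end{la}

\begin{pf}
Compute the local certificates $\Lambda_T$ for the current coset and all
$t$-element sets $T\subseteq D$.  By canonicity $A_T\leq\Lambda_T^*$, so
$\Lambda_T^*$ is giant on $T$, and a point unaffected for $A_T$ is
unaffected for $\Lambda_T^*$.  Conversely, the elements of $\Lambda_T^*$
that fix all its unaffected points, in $X$ and in the action containing
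$y$, belong to $A$ and form a group that is giant on $T$.  So the two
groups affect the same points.  Hence $i\in\supp_A(y)$ if and only if
$\Lambda_T^*$ affects $y$ for every $T$ containing $i$.
\end{pf}

\subsection{Making the Supports Agree}

The two supports can differ.  Let $\Sym(D)\times\Sym(D')$ act on
$D\times D'$, and let $x$ describe a bijection between $D$ and $D'$.
Then $\supp(i,j')=\{i\}$, whereas $\supp_A(i,j')$ also contains the
partner of $j'$.  We show that a second large alternating group is
always responsible for such a difference, and then we remove that group.

Choose a chief series of $G$ passing through
$$
\ker\phi=K_0>K_1>\dots>K_r=1.
$$
Call $K_i/K_{i+1}$ \emph{large} if it is a direct power of $\Alt(m')$
with $m'\geq\ell^3$.  In that case $G$ acts by conjugation on the set
$\hat E_i$ of its simple factors and on the set $\hat Y_i$ of the
natural point stabilizers in these factors.  Thus $\hat Y_i$ is divided
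into \emph{parts} of size $m'$, indexed by $\hat E_i$, and $K_i$ induces
on it the direct product of the alternating groups of the parts.  The
exponent of 2 in $|\Alt(m')|$ is at least $m'/2$, and that in $n!$ is
less than $n$.  Therefore
$$
|Y_i|<2n\qquad\text{and}\qquad|E_i|<2n/\ell^3.
$$

\begin{la}\label{agree}
Suppose that all points of $Y_i$ are good for every large factor with
$i<j$.  Then so are all points of any action on which $K_j$ is trivial.
\end{la}

\begin{pf}
In this proof identify $\Lambda^*$ with $G$ by means of one ordering.
Let $z$ be a point of the given action, $\sigma=\supp(z)$, and
$T=D-\sigma$.  Let $P$ consist of the points of $D$ and of the sets
$Y_i$, $i<j$, whose supports lie in $\sigma$.  Let $M$ be the subgroup
of $G_T$ that fixes every point of $P$ and every point of the given
action with support in $\sigma$.  Then $M$ is normal in $G_T$, it
contains $K_j$, and it is giant on $T$ by Lemma~\ref{local}.

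Since the points of $P$ are good, the same lemma gives a subgroup
$B\leq A$ that fixes $P$ pointwise and has $\phi(B)=\Alt(T)$.  Take $B$
minimal.  Its proper normal subgroups then lie in $\ker\phi$, so every
nontrivial quotient of $B$ maps onto $\Alt(T)$.  It suffices to prove
$B\leq M$, for then $B$ fixes $z$ and $\supp_A(z)\subseteq\sigma$.

Certainly $B\leq MK_0$.  Suppose $B\leq MK_i$ with $i<j$, and consider
$$
MK_i/MK_{i+1}\cong K_i/(K_i\cap M)K_{i+1}.
$$
If the image of $B$ here is nontrivial, then the simple factors of
$K_i/K_{i+1}$ have $\Alt(T)$ as a section.  A composition factor of $G$
is also one of some primitive group of degree at most $n$.  Since
$|T|\geq\ell^3$, Theorem~\ref{prim} shows that $K_i/K_{i+1}$ is large.

The displayed group is then the product of some of the simple factors.
Let $Y'$ be the union of their parts.  Since $[M,K_i]\leq K_i\cap M$,
the group $M$ centralizes these factors and so fixes $Y'$ pointwise.  As
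$M$ is giant on $T$, this implies $Y'\subseteq P$.  Hence $B$ too fixes
$Y'$ pointwise.  If an element of $B$ is written as $\mu\kappa$ with
$\mu\in M$ and $\kappa\in K_i$, it follows that $\kappa$ is trivial on
$Y'$.  So the image of $B$ is trivial after all, and $B\leq MK_{i+1}$.
By induction $B\leq MK_j=M$.
\end{pf}

\begin{la}\label{link}
If some $Y_j$ contains a point that is not good, then a program
canonically constructs a proper subcoset of $\Lambda$, using only short
calls.
\end{la}

\begin{pf}
Take the least such $j$ and omit the subscript.  Write $Y_e$ for the
part indexed by $e\in E$.  The group $K_j$ is trivial on $\hat E$, so
every $e$ is good by Lemma~\ref{agree}.  It is transitive on each part
and trivial on $\hat D$, so $\supp(y)=\supp(e)$ for $y\in Y_e$.  Divide
$Y_e$ into \emph{cells}
$$
Y_{e,\tau}=\{y\in Y_e:\supp_A(y)-\supp(e)=\tau\},
$$
where $\tau\subseteq D-\supp(e)$ and $|\tau|\leq\ell$.  Because $e$ is
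good, the size of a cell depends only on $e$ and $|\tau|$.  The lists of
these sizes form a string on $E$.  If it is not constant, place it by a
short call and pull back; the subcoset is proper because $G$ is
transitive on $\hat E$.

So suppose the sizes depend only on $|\tau|$.  Divide each numerical
part $\hat Y_{\hat e}$ into cells of those sizes, indexed by the
corresponding subsets of $\hat D$.  For a subcoset
$\Lambda'\subseteq\Lambda$, let $C(\Lambda')$ consist of the orderings
of $D\cup Y$ which, for some $\lambda\in\Lambda'$, agree with $\lambda$
on $D$ and send every cell $Y_{e,\tau}$ onto the numerical cell indexed
by $(e^\lambda,\tau^\lambda)$.  A program obtains it by inducing a coset
on $D$ and the indices of the nonempty cells, summing the cosets
\op{All} on the cells, and shifting.  Put $C=C(\Lambda)$.

Let $Z$ be the product of the alternating groups of the numerical parts.
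It lies in the group of $\Lambda^{D\cup Y}$ and is normalized by the
group of $C$.  To apply \op{Meet} we need
\begin{equation}\label{cover}
\Lambda^{D\cup Y}\subseteq CZ.
\end{equation}
If some cell has two points, then every part contains such a cell.  We
can use it to adjust the sign on that part, and (\ref{cover}) follows.

Suppose instead that no cell has two points.  Then each
$\lambda\in\Lambda$ determines a single $\lambda'\in C$, and
$(\lambda g)'=\lambda'g'$, where $g\mapsto g'$ is a second action of
$G$.  Let $\eps(\lambda,\hat e)$ be the sign of $\lambda^{-1}\lambda'$
on $\hat Y_{\hat e}$.  Let $G$ act on $\hat E\times\{\pm1\}$ by sending
$(\hat e,\eps)$ to $(\hat e^g,\eps\delta)$, where $\delta$ is the sign
of $g^{-1}g'$ on the part indexed by $\hat e^g$.  Then $g$ carries the
graph of the function $\eps(\lambda,\cdot)$ to that of
$\eps(\lambda g,\cdot)$.  These graphs therefore come from a single
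subset of the unordered copy.

A program can compute this subset.  A point of the copy is given by a
pair $(\hat e,\eps)$ and a coset $\Lambda'$ whose members send one part
$Y_e$ to $\hat Y_{\hat e}$ and agree on $\eps(\lambda,\hat e)$.  To find
this sign, restrict both $\Lambda'^{\,Y}$ and $C(\Lambda')$ to $Y_e$,
multiply them by the alternating group, and compare.

If $\Lambda$ does not decide the subset, place it and pull back.  The
call is short since $2|E|\leq n/2$, and we are finished.  If $\Lambda$
does decide it, then $\eps(\lambda,\hat e)$ is independent of $\lambda$.
Interchange two nonempty numerical cells in each part where the sign is
$-1$.  Then (\ref{cover}) holds.

Now \op{Meet} produces $C\cap\Lambda^{D\cup Y}$, which we pull back.
Some cell with $\tau\neq\varnothing$ is nonempty, so each part has
several nonempty cells.  Thus some element of $Z$ fails to preserve the
cells while fixing their indices, and the subcoset is proper.
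\end{pf}

Apply Lemma~\ref{link} repeatedly, recomputing the series and the
supports each time.  After at most $\log n!$ steps it no longer applies.
Then Lemma~\ref{agree}, with $j=r$, shows that every point of $X$ is
good.

\subsection{Correcting All Fibers at Once}

If no orbit of $\Lambda$ has more than $n/2$ points, a short call
finishes the placement.  Otherwise let $\Delta$ be the large orbit, and
let $s$ be the size of the supports of its points.  Fewer than a tenth
of the points of $X$ have labels disjoint from $D$, and no label
includes $D$.  So the stabilizer of some point of $\Delta$ preserves a
nonempty proper subset of $D$, and $1\leq s\leq\ell$.  For an
$s$-element set $\sigma\subseteq D$, the \emph{fiber} $B_\sigma$ is the
set of points of $\Delta$ with support $\sigma$.  All fibers have the
same size.

Branch over the cosets of the pointwise stabilizer of the first $s(t-1)$
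numbers in $\hat D$.  Consider one branch $\Lambda_1$, and let
$S\subseteq D$ be the set sent to those numbers.  Call a fiber, and its
points, \emph{near} if $\sigma$ meets $S$ and \emph{far} otherwise.  The
proportion of near fibers is at most $\ell^2t/m\leq1/2$.  So we can
place $x$ on the near points by a short call, obtaining
$\Lambda_2\subseteq\Lambda_1$.  By canonicity, $\Lambda_2^*$ contains
the pointwise stabilizer of $S$ in $A$.  In particular, it is transitive
on the far fibers.

For a far fiber $B_\sigma$, consider the elements of $\Lambda^*$ that
fix all points of $D$ and of the other far fibers.  Let $Z_\sigma$ be
the group that they induce on $B_\sigma$.  These are the changes that
can be made in one far fiber without disturbing the others.  The next
lemma says that no other changes remain to be made.  Its iterated
commutator is a nonabelian version of the product of differences used
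for FI-modules in \cite{ce}.

\begin{la}\label{comm}
For every $g\in\Lambda_2^*$ and every far fiber $B_\sigma$, the
restrictions of $x^g$ and $x$ to $B_\sigma$ lie in the same orbit of
$Z_\sigma$.
\end{la}

\begin{pf}
Multiplying $g$ on the left by an element of $A$ that fixes $S$
pointwise does not change $x^g$.  So we may assume that $g$ fixes each
point of $\sigma=\{i_1,\dots,i_s\}$.  Divide $S$ into sets
$S_1,\dots,S_s$ of size $t-1$, and put $T_j=S_j\cup\{i_j\}$.  All points
of $X$ and $D$ are good.  So Lemma~\ref{local} provides $f_j\in A$ that
moves $i_j$ and is trivial on the set $P_j$ of points of $X$ and $D$
whose supports miss $T_j$.  Define
$$
g_0=g,\qquad g_j=(f_j^{-1}g_{j-1}^{-1}f_j)\,g_{j-1}.
$$

Each $P_j$ is invariant under $g$ and under all of $f_1,\dots,f_s$.
Hence $g_j$ is trivial on $P_j$, and so are $g_{j+1},\dots,g_s$.  The
only $s$-element subset of $D-S$ that meets every $T_j$ is $\sigma$.
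Thus $g_s$ is trivial on all far fibers except $B_\sigma$.  On $D$, the
elements $g$ and $f_1$ move disjoint sets of points, so $g_1$, and with
it $g_s$, is trivial on $D$.  The restriction of $g_s$ to $B_\sigma$
therefore belongs to $Z_\sigma$.

Expanding the definition, we have $g_s=wg$.  Here $w$ is a product of
elements $f^{-1}g^{\pm1}f$, where each $f$ is a product of one or more
distinct $f_j$'s.  Such an $f^{-1}$ carries $B_\sigma$ to a fiber
$B_{\sigma'}$, where $\sigma'\subseteq S\cup\sigma$ and $\sigma'$ meets
$S$.  The element $g$ maps this near fiber to itself and preserves $x$
on it, and $f$ preserves $x$ everywhere.  So $w$ maps $B_\sigma$ to
itself and preserves $x$ there.  Hence $x^g$ and $x^{g_s}$ agree on
$B_\sigma$.
\end{pf}

Let $Z$ be the numerical counterpart of the direct product of the groups
$Z_\sigma$, acting on the far positions.  It is computed from $G$ by
taking pointwise stabilizers, and it is a normal subgroup of the group
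of the restriction of $\Lambda_1$ to the far points.  Restrict
$\Lambda_2$ to the far points and multiply by $Z$.  Call the result
$\Lambda_3$; it is included in the restriction of $\Lambda_1$.

Let $\hat B$ be the first numerical far fiber, and let $Z_0$ be the
factor of $Z$ acting on it.  For each far fiber $B$, let $\Lambda_B$ be
the coset of bijections $B\to\hat B$ induced by members of $\Lambda_3$.
These cosets are obtained by splitting and restriction.  They have a
common group, in which $Z_0$ is normal.  By Lemma~\ref{comm}, all the
strings that they produce on $\hat B$ lie in one orbit of $Z_0$.  In
particular, the pairs $(\Lambda_B,x|B)$ are all isomorphic.

Place $x|B$ in $\Lambda_B$, for all $B$ in parallel, by short calls.  By
canonicity the results $C_B$ have the same group and give the same
string, and $C_B$ contains every member of $\Lambda_B$ that gives this
string.  Therefore
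\begin{equation}\label{fiber}
\Lambda_B=C_BZ_0.
\end{equation}

For each numerical far fiber $\hat B'$, choose an element $h_{\hat B'}$
of the group of $\Lambda_3$ that sends $\hat B$ to $\hat B'$.  Let $C$
consist of the orderings that match the far fibers with the numerical
far fibers in any way and use a member of $C_Bh_{\hat B'}$ whenever they
match $B$ with $\hat B'$.  This is a shift of the sum of the $C_B$ over
all orderings of the set of far fibers.  It decides $x$ on the far
points, and its group normalizes $Z$.  Equation (\ref{fiber}), applied
to each fiber separately, gives $\Lambda_3\subseteq CZ$.

So \op{Meet} produces $C\cap\Lambda_3$.  Pull it back to $\Lambda_1$.
The result decides $x$ on the far points.  It need no longer decide $x$
on the near points, but every undecided orbit now consists of near
points or lies outside $\Delta$.  One more short call completes the
placement in this branch, and with it the description of the procedure.

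\section{Quasi-Polynomial Time}\label{time}

Whenever the procedure terminates, it returns a canonical subcoset that
decides the string.  It remains to bound the recursion.

\begin{la}\label{drops}
In a chain of recursive calls with parameter $N$, at most $O(\ell^2)$
consecutive calls are reductions.
\end{la}

\begin{pf}
For a prime $p$, let $w_p(G)$ be the largest size of an orbit of a
$p$-subgroup of $G$.  It does not increase when we pass to a subgroup or
restrict to an orbit.

Consider a reduction from $G$ to $H$, made for a giant action $\phi$ of
degree $m$, and let $0.9m<p\leq m$.  Take a $p$-subgroup $P\leq H$ with
an orbit $O$ of size $w_p(H)$.  Since $p$ does not divide $|\phi(H)|$,
we have $P\leq\ker\phi$, and so all points of $O$ have the same label.
Choose a $p$-cycle $c$ that does not preserve this label.  A Sylow
$p$-subgroup of $\phi^{-1}\langle c\rangle$ containing $P$ maps onto
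$\langle c\rangle$.  One of its orbits includes $p$ translates of $O$
with different labels.  Hence $w_p(G)\geq p\,w_p(H)$.

Thus each prime serves in this way for at most $\ell$ of the reductions.
By the prime number theorem, some set of $O(\ell)$ primes meets all the
intervals $(0.9m,m]$ with $\ell^4<m\leq N$.
\end{pf}

\begin{thm}\label{placing}
A BGS+Coset program places every string in every coset of orderings in
quasi-polynomial time.
\end{thm}

\begin{pf}
First leave out the auxiliary placements of Lemma~\ref{reduce}.  A call
with parameter $N$ performs $2^{\ell^{O(1)}}$ operations and recursive
calls, and each of those calls is short or a reduction.  A chain
contains at most $\ell$ short calls, so by Lemma~\ref{drops} its length
is $O(\ell^3)$.  The total work is therefore $2^{\ell^{O(1)}}$.  This
also bounds the number of auxiliary placements requested and the number
of objects created.

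Every group passed to a short call or a reduction is a section of the
caller's group.  So, in an auxiliary placement for $\Sym(v)$, all giant
actions have degree at most $v$, and the auxiliary placements requested
in turn are for groups $\Sym(v')$ with $v'\leq v/10$.  If the original
domain has size $n$, auxiliary placements are thus nested to depth
$O(\log n)$.  The size of the domain of each depends only on the degree
of the giant action that requested it, and is $n^{O(\log n)}$.  So
$\ell=O(\log^2n)$ at every level.  The total cost is bounded by a
product of $O(\log n)$ factors of the form $2^{(\log n)^{O(1)}}$.
\end{pf}

\begin{thm}\label{main}
For each vocabulary, a BGS+Coset program constructs an ordered copy of
every finite structure in quasi-polynomial time.  A Boolean query is
decidable by a Turing machine in quasi-polynomial time if and only if it
is decidable by a quasi-polynomially bounded BGS+Coset program.
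\end{thm}

\begin{pf}
Replace functions by their graphs.  Let $I$ be the universe and let
$r\geq2$ bound the arities.  Assign to each tuple in $I^r$ a code for
the atomic facts about it, and place this string in the coset induced by
$\op{All}(I)$.  The resulting numerical string describes a copy of the
input on the number $|I|$.  Any Turing machine can now be simulated on
this copy.  The converse is Proposition~\ref{sim}.
\end{pf}

The pairs consisting of a program and an explicit bound
$2^{\lceil\log(n+2)\rceil^k}$ form a recursive set.  So they constitute
a logic that captures quasi-polynomial time, with an effective
translation into clocked machines.

\begin{rmk}
It is observed in \cite{bgs2} that \cpt\ decides all PTime properties of
a definable substructure $P$ when $|P|!\leq|I|$.  By
Theorem~\ref{main}, there is an $\eps>0$ such that \cpto\ does so
whenever $|P|\leq2^{(\log|I|)^\eps}$.
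\end{rmk}

\section{Open Problems}

We have not settled whether there is a logic for PTime.  Our results
show that every PTime query has a choiceless algorithm with at most
quasi-polynomial cost, provided cosets are admitted as data.  They
suggest the following questions.
\begin{ls}
\item Does \cpto\ capture PTime?  A proof by canonization would put
graph isomorphism in PTime.  A counterexample would have quasi-polynomial
choiceless complexity, and its hard instances would contain subdivisions
of arbitrarily large complete graphs.
\item Can the bound in Theorem~\ref{main} be lowered to $n^{O(\log n)}$,
matching the bound announced for isomorphism in \cite{hj}?  We have made
no attempt to optimize the exponent.
\item Are cosets needed as data in Theorem~\ref{main}, or would an
operator on explicitly generated groups, such as that of \cite{dahan},
suffice?
\end{ls}

\end{document}
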